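# Asymptotic stability of the source-type solutions of the thin-film equation for all mobility exponents 0 < n < 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<n<3$ the thin-film equation $h_t+(h^nh_{yyy})_y=0$ has a compactly supported self-similar solution with zero contact angle. Its stability has been proved only for $n=1$. For every $0<n<3$ we show that the linearized operator has real, simple, positive eigenvalues, and that the solution is nonlinearly asymptotically stable with a sharp rate. For $n\ne 3/2$ the perturbation need only be small in the Lipschitz norm of the Lagrangian map. The main step is an exact factorization of the linearized operator in mass coordinates. A concavity property of the profile makes both factors positive Sturm–Liouville operators.

## 1. Introduction

We study the free boundary problem
$$
\begin{aligned}
&h_t+(h^nh_{yyy})_y=0&&\text{for } y_-(t)<y<y_+(t),\\
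&h=h_y=0,\quad \dot y_\pm=\lim h^{n-1}h_{yyy}&&\text{at } y=y_\pm(t).
\end{aligned}\tag{1.1}
$$
It models a spreading droplet in complete wetting. The case $n=2$ corresponds to Navier slip.

Bernis, Peletier and Williams [2] proved that for $0<n<3$ there is an even function $H\in C^1[-1,1]$, positive and smooth on $I=(-1,1)$, with
$$H^{n-1}H'''=x,\qquad H(\pm1)=H'(\pm1)=0. \tag{1.2}$$
They also proved that, as $d=1-|x|\to0$,
$$
H\sim c\,d^2\ \ (n<\tfrac32),\qquad H\sim c\,d^2|\log d|^{2/3}\ \ (n=\tfrac32),\qquad H\sim c\,d^{3/n}\ \ (n>\tfrac32), \tag{1.3}
$$
with $c=c(n)>0$. Extend $H$ by zero. The *source-type solution* of (1.1) is
$$R(t)^{-1}H\big(y/R(t)\big),\qquad R(t)=(1+(n+4)t)^{1/(n+4)}.$$
Other masses are obtained by scaling, so we always assume $\int h=\int H$.

### Previous results

Source-type solutions are expected to govern the long-time behaviour of droplets; see [1].

For $n=1$ the profile is a polynomial and the linearization is self-adjoint. In this case convergence was proved by Carrillo and Toscani [4], and in higher dimensions by Matthes, McCann and Savaré [15]. The spectrum was computed in [3, 16]. Stability including the free boundary is due to Gnann [8] and Seis [18]. Gnann and Ibrahim [9] recently treated a non-explicit profile, for the equation with gravity, still with $n=1$.

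For $n\neq1$, Bernoff and Witelski [3] identified the eigenvalues that come from symmetries and found linear stability numerically. The rigorous work concerns the regularity of $H$ [1, 7] and perturbations of explicit power-law profiles on a half-line. The latter were treated by Giacomelli, Gnann, Knüpfer and Otto [6] for $n=2$, and by Gnann and Wisse [10] for $n\in(1,3)\setminus\{3/2\}$. In [10, §2.1.1], coercivity of the linearization at a non-explicit profile is named as the obstacle to treating droplets. To my knowledge, neither spectral nor nonlinear stability of $H$ has been proved for any $n\ne1$.

### New results

Define the mass coordinate $x\in I$ by
$$\int_{-\infty}^{Y(t,x)}h(t,y)\,dy=\int_{-1}^xH.$$
Then $h(t,Y)=H/Y_x$, and (1.1) becomes
$$Y_t=V(Y_x),\qquad V(v)=(H/v)^{n-1}(v^{-1}\partial_x)^3(H/v).$$
With $p=1/v$, equation (1.2) gives
$$
V=xp^{n+3}+H^{n-1}p^n\big[6H''p^2p'+H'(4p^2p''+7pp'^2)+H(p^2p'''+4pp'p''+p'^3)\big]. \tag{1.4}
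$$
Put $s=\log R$ and $Y_x=R(1+u)$. Since $\dot R=R^{-n-3}$ and $V$ is homogeneous of degree $-n-3$,
$$u_s=F(u):=\partial_xV(1+u)-(1+u). \tag{1.5}$$
The linearization at $u=0$ is $u_s+Au=0$, where
$$Au=\big(H^{n-1}(Hu'''+4H'u''+6H''u')\big)'+(n+3)xu'+(n+4)u. \tag{1.6}$$

**Theorem 1.** *Let $0<n<3$. The numbers $\lambda\in\mathbb C$ for which $A\phi=\lambda\phi$ has a nonzero bounded solution on $I$ form a real sequence*
$$n+4=\lambda_1<\lambda_2<\lambda_3<\cdots\to\infty .$$
*They are algebraically simple and make up the whole spectrum of the realization of $A$ in Section 4. The eigenfunction $\phi_j$ has exactly $j-1$ zeros in $I$, and $\phi_1=1$.*

The variable $u$ does not see translations. For the displacement $Y/R-x$ there is exactly one more eigenvalue, equal to $1$, with constant eigenfunction.

Let $\|u_0\|_*=\|u_0\|_{L^\infty(I)}$ if $n\ne3/2$. For $n=3/2$ we use a slightly stronger norm, defined in (4.3). It is controlled by any Hölder norm on $[-1,1]$, and also by $\|u_0\log^{5/2}(e/(1-x^2))\|_\infty$.

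**Theorem 2.** *Let $0<n<3$. There are $\varepsilon_0,C>0$ with the following property. Suppose the mass map $Y_0$ of $h_0$ is Lipschitz and $\varepsilon:=\|Y_0'-1\|_*\le\varepsilon_0$. Then (1.1) has a global solution, classical for $t>0$, with $Y(t,\cdot)\to Y_0$ uniformly as $t\to0$. There are $t_*,y_*$ with $|t_*|+|y_*-Y_0(0)|\le C\varepsilon$ such that, with $R_*=R(t+t_*)$,*
$$
\Big\|\frac{Y(t,\cdot)-y_*}{R_*}-x\Big\|_{W^{1,\infty}(I)}\le C\varepsilon\,(1+t)^{-\lambda_2/(n+4)}\qquad(t\ge0). \tag{1.7}
$$
*The same bound holds for*
$$\sup_{z\in\mathbb R}\big|R_*h(t,y_*+R_*z)-H(z)\big|\qquad\text{and}\qquad\Big|\frac{y_\pm(t)-y_*}{R_*}\mp1\Big|.$$
*The exponent $\lambda_2/(n+4)>1$ in (1.7) is optimal.*

For $n\ne 3/2$, the theorem applies in particular to every measurable $h_0$ of the right mass with $(1-\varepsilon)H\le h_0\le(1+\varepsilon)H$ and $\varepsilon$ small. The solution is unique in the class of Proposition 9. We do not claim uniqueness among all weak solutions, or convergence for large data.

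### Method

The starting point is an idea used by Li, Liu and Peschka [13] for shallow water with surface tension. They work in mass coordinates relative to the equilibrium. There the capillary operator has the coefficient $2H'^2-4HH''$, and concavity of the equilibrium gives it a sign. This coefficient also appears in [9].

Our profile is not concave, and for $n\neq 1$ we have no symmetric energy. However, $H^{n/3}$ is concave, and this makes $G=(4-n)H'^2-4HH''$ positive. Using $G$ we factor $A$ into two second-order operators, each with a maximum principle. Total positivity then replaces self-adjointness.

Near the contact lines we use coercivity of the indicial polynomial, as in [6, 10], together with Agmon's exponential weights. The scale-invariant norms for rough data are in the spirit of [12, 18].

Throughout, constants depend only on $n$ unless stated otherwise, and $\langle\tau\rangle=(1+\tau^2)^{1/2}$.

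## 2. Concavity and factorization

Let $\nu=\min(2,3/n)\in(1,2]$. As $x\to1$,
$$\frac{d\,H'}{H}\to-\nu,\qquad \frac{d^2\,H''}{H}\to\nu(\nu-1),\qquad \frac{d^3\,H'''}{H}\to\nu(\nu-1)(2-\nu). \tag{2.1}$$
To see this, insert (1.3) into $H'''=xH^{1-n}$. If $n<3/2$, then $H'''$ is integrable and $H''\to2c$. If $n>3/2$, then $H'''\sim c'd^{\nu-3}$. If $n=3/2$, then $H'''\sim c'd^{-1}|\log d|^{-1/3}$. In the last two cases integrate three times, using $H(1)=H'(1)=0$. For $n=3/2$ this also gives
$$d^3\,H'''/H\sim 4/(3|\log d|). \tag{2.2}$$

Define the even functions
$$E=4H-nxH',\qquad G=(4-n)H'^2-4HH'',\qquad J=2HH''^2-H'^2H''-HH'H'''.$$
We will use (1.2) and its derivative,
$$HH''''=H^{2-n}+(1-n)H'H'''. \tag{2.3}$$

**Lemma 3.** *The function $H^{n/3}$ is concave on $I$, and $E,G>0$ on $I$.*

*Proof.* On $(0,1)$ we have $H'''>0$. So $H'$ is strictly convex there and vanishes at both ends. Hence $H'<0$ on $(0,1)$ and $H''(0)<0$. This gives $E>0$.

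Let $\Phi=(3-n)H'^2-3HH''$. By (2.3),
$$\Phi'=(3-2n)H'H''-3HH''',\qquad \Phi''=(3-2n)H''^2+(n-3)H'H'''-3H^{2-n}.$$
Therefore
$$\Phi''-\frac{H''}{H'}\Phi'+\frac{H'''}{H'}\Phi=-3H^{2-n}<0\quad\text{on }(0,1).$$
Since $H'''/H'<0$, the function $\Phi$ has no negative interior minimum. Also $\Phi(0)>0$, and $\Phi=O(H^2/d^2)\to0$ as $x\to1$. Thus $\Phi\ge0$, which is the asserted concavity. Finally, $G=\frac43\Phi+\frac n3H'^2>0$. ∎

**Proposition 4.** *We have $A=\mathcal B\,\mathcal C$, where*
$$\mathcal Bw=-\Big(\frac{H^{n-1}}{G}w'\Big)'+\frac{E}{G^2}w,\qquad \mathcal Cu=-\frac{G^2}{H^2}\Big(\frac{H^3}{G}u'\Big)'+(n+4)Ju .$$

*Proof.* Differentiation and (2.3) give
$$
\begin{aligned}
E'&=(4-n)H'-nxH'',\\
G'&=(4-2n)H'H''-4HH''',\\
G''&=(4-2n)(H''^2-H'H''')-4H^{2-n},\\
J'&=3HH''H'''+(n-3)H'^2H'''-H'H^{2-n}.
\end{aligned}
$$
Substituting these and using (1.2), we obtain five identities:
$$
\begin{aligned}
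&\text{(i)}&& H'E'-H''E=G,\\
&\text{(ii)}&& 4HE'-(4-n)H'E=nxG,\\
&\text{(iii)}&& H'G'-2H''G=4J,\\
&\text{(iv)}&& 4H^{n-1}J'=-3xG-H'E,\\
&\text{(v)}&& HG''-2H'G'+3H''G+(n+4)J=-H^{2-n}E.
\end{aligned}
$$
By (i) and (iii),
$$(H'E/G)'=1-4EJ/G^2. \tag{2.4}$$

Let $w=\mathcal Cu=-HGu''-(3H'G-HG')u'+(n+4)Ju$. By (v),
$$w'=-G(Hu'''+4H'u''+6H''u')-H^{2-n}Eu'+(n+4)J'u .$$
Then (iv) gives
$$-\frac{H^{n-1}}Gw'=H^{n-1}(Hu'''+4H'u''+6H''u')+\frac{HE}Gu'+\frac{n+4}4\Big(3x+\frac{H'E}G\Big)u .$$
Differentiate this and add $Ew/G^2$. The first term on the right produces the first term of (1.6). In what remains, the terms with $u''$ cancel. The coefficient of $u$ is $n+4$, by (2.4). The coefficient of $u'$ is
$$\frac{4HE'-(4-n)H'E}{4G}+\frac{3(n+4)}4x=(n+3)x,$$
by (ii). ∎

## 3. The operator near the contact lines

Use the variable $\tau\in\mathbb R$ defined by $x=\tanh(\tau/2)$. Put
$$\rho=\tfrac12(1-x^2),\qquad D=\partial_\tau=\rho\,\partial_x,\qquad \kappa=H^n/\rho^4,$$
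$$a_1=\rho H'/H,\qquad a_2=\rho^2H''/H,\qquad a_3=\rho^3H^{-n}.$$
Then $Dx=\rho$ and
$$Da_1=a_2-xa_1-a_1^2,\qquad Da_2=xa_3-2xa_2-a_1a_2,\qquad Da_3=-(3x+na_1)a_3. \tag{3.1}$$

Let $\mathcal S$ be the algebra of smooth functions of $\tau$ that have finite limits at $\pm\infty$ and bounded derivatives of all orders. The derivatives of such a function tend to zero. By (2.1) and (3.1), $x,a_1,a_2,a_3\in\mathcal S$, and the limits of the $a_j$ at $+\infty$ are those in (2.1). The function $\kappa$ is even, and
$$D\log\kappa=4x+na_1\to\pm k\quad(\tau\to\pm\infty),\qquad k:=4-n\nu\ge1.$$
The operator $A$ commutes with reflection, so we describe only the end $\tau\to+\infty$.

**Lemma 5.** *We have $A=n+4+\kappa P$, where $P=D^4+c_3D^3+c_2D^2+c_1D$ and $c_j\in\mathcal S$. As $\tau\to+\infty$, the coefficients tend to those of*
$$\pi(\zeta)=\zeta(\zeta+\beta)(\zeta-\alpha)(\zeta-\nu-1),\qquad 0<\alpha\le2,\quad\beta\ge0 .$$
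*If $n\ne3/2$, then $\beta>0$. If $n=3/2$, then $\alpha=2$, $\beta=0$ and $c_1\sim12/\tau$.*

*Proof.* Since $\rho^2\partial_x^2=(D+x)D$ and $\rho^3\partial_x^3=(D+2x)(D+x)D$, formula (1.6) gives
$$P=(n+3)xa_3D+(D+3x+na_1)\big[(D+2x)(D+x)+4a_1(D+x)+6a_2\big]D.$$
For $n\le3/2$ the limit polynomial is $\zeta(\zeta+3-2n)(\zeta-2)(\zeta-3)$. For $n>3/2$ it is
$$\zeta(\zeta-\nu-1)\big(\zeta^2+(4-3\nu)\zeta-3(\nu-1)(2-\nu)\big).$$
The quadratic factor is negative at $0$ and equals $3(2-\nu)(3-\nu)>0$ at $2$. This proves the claims on $\alpha$ and $\beta$.

Let $n=3/2$. By (2.2), $a_3\sim4/(3\tau)$. Integrating $(H'+d\,H'')'=d\,H'''$ and $(2H+d\,H')'=H'+d\,H''$ from $x=1$ gives
$$H'+d\,H''\sim-d^2H''',\qquad 2H+d\,H'\sim\tfrac12d^3H'''.$$
Hence $a_1=-2+\frac12a_3+o(a_3)$ and $a_2=2-\frac32a_3+o(a_3)$. By (3.1), $Da_1$ and $Da_2$ are $o(a_3)$. With $q=\rho+2x^2+4xa_1+6a_2\to6$, we find
$$c_1=\tfrac92xa_3+Dq+(3x+\tfrac32a_1)q=9a_3+o(a_3)\sim12/\tau.\qquad∎$$

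In the polynomial
$$\pi(\zeta+\tfrac\alpha2)=(\zeta^2-\tfrac{\alpha^2}4)(\zeta+\tfrac\alpha2+\beta)(\zeta+\tfrac\alpha2-\nu-1)$$
the constant coefficient is positive and the coefficient of $\zeta^2$ is negative. Fix $\theta$ with $\theta k$ slightly smaller than $\alpha/2$. Then $0<\theta<1$. Put $\delta=0$ if $n=3/2$. Otherwise fix a small $\delta$ with $0<\delta<\min(\theta,1-\theta,\beta/k)$. We can make these choices so that
$$\pi(\gamma)>0>\pi''(\gamma),\qquad\gamma:=(\theta-\delta)k. \tag{3.2}$$

## 4. Linear estimates

Our norms depend on a time scale $\sigma\in(0,1]$. All constants are independent of $\sigma$. Put $\ell_\sigma=(1+1/(\sigma\kappa))^{-1/4}$ and
$$
\omega_\sigma=\tilde\omega_\sigma=(1+\sigma\kappa)^{-\delta}\quad(n\ne\tfrac32),\qquad
\omega_\sigma=\langle\tau\rangle^{-5/2},\quad\tilde\omega_\sigma=\langle\tau\rangle^{-3/2}\quad(n=\tfrac32).
$$
These weights have uniformly bounded logarithmic derivatives, and
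$$\tilde\omega_\sigma^2\le\omega_\sigma\le\tilde\omega_\sigma\le1,\qquad |c_1|\tilde\omega_\sigma+\kappa^{-1}\le C\omega_\sigma. \tag{4.1}$$
With $U_\sigma=(\kappa+\sigma^{-1})\omega_\sigma=\kappa\ell_\sigma^{-4}\omega_\sigma$, define
$$
\begin{aligned}
\|f\|_{0,\sigma}&=\|f/U_\sigma\|_\infty,\\
\|u\|_{1,\sigma}&=\|u\|_\infty+\|\ell_\sigma Du/\tilde\omega_\sigma\|_\infty+\sum_{j=2}^4\|\ell_\sigma^jD^ju/\omega_\sigma\|_\infty,\\
[f]_\sigma&=\inf\big\{\|\ell_\sigma^3(|g|+|g_1|)/\omega_\sigma\|_\infty:\ f=\kappa(g+Dg_1)\big\}.
\end{aligned}\tag{4.2}
$$
The first two norms define Banach spaces $X_0\subset L^\infty_{\rm loc}(\mathbb R)$ and $X_1\subset W^{4,\infty}_{\rm loc}(\mathbb R)$, which do not depend on $\sigma$. For fixed $\sigma$, $[\cdot]_\sigma$ is a continuous seminorm on $X_0$. We have $\|u\|_{1,\sigma}\le\|u\|_{1,1}$.

The embedding $X_1\subset C[-1,1]$ is compact, because $\tilde\omega_1$ is integrable in $\tau$. Also $L^\infty\subset X_0$. By (4.1), $A:X_1\to X_0$ is bounded. We regard $A$ as an operator in $X_0$ with domain $X_1$.

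For $n=3/2$, the norm in Theorem 2 is
$$\|u_0\|_*=\inf_{v\in X_1}\big(\|v\|_{1,1}+\|\langle\tau\rangle^{5/2}(u_0-v)\|_\infty\big). \tag{4.3}$$
Taking $v$ affine in $x$, or $v=0$, gives the two bounds stated in the introduction.

**Lemma 6.** *If $u\in W^{4,\infty}_{\rm loc}$, $u=O(\kappa^\theta)$ and $Au\in X_0$, then $u\in X_1$ and*
$$\|u\|_{1,\sigma}\le C\big(\|Au\|_{0,\sigma}+\sigma^{-1}\|u\|_{0,\sigma}\big).$$

*Proof.* The bracket is finite because $\theta+\delta<1$. Normalize it to $1$ and drop the index $\sigma$. Then $g=Pu$ satisfies $|g|\le C\ell^{-4}\omega$, and $|u|\le(1+\sigma\kappa)\omega$. Since $P$ has bounded coefficients, the interpolation inequalities on an interval give
$$\sum_{j=0}^4\ell^j|D^ju|(\tau)\le C\sup_{|\tau'-\tau|\le\ell(\tau)}\big(|u|+\ell^4|g|\big)(\tau'). \tag{4.4}$$
In particular $D^ju=O(\kappa^\theta)$ for $j\le4$.

Fix a large $\tau_*=\tau_*(n)$, and let $\tau_0$ be the least $\tau\ge\tau_*$ with $\sigma\kappa(\tau)\ge1$. On $[0,\tau_0]$ we have $\sigma\kappa\le C$. So (4.4) gives $\ell^j|D^ju|\le C\omega$ there, for $0\le j\le4$.

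On $[\tau_0,\infty)$ the weight $\ell$ is comparable to $1$. Let $w=Du$. Put $\mu=\beta$ if $n\ne3/2$, and $\mu=2/\tau$ if $n=3/2$. By Lemma 5,
$$(D-\alpha)(D-\nu-1)(D+\mu)w=g-\mathcal Rw,\qquad \mathcal R=r_2D^2+r_1D+r_0,$$
where $r_1,r_2=o(1)$ and $r_0=o(\omega/\tilde\omega)$ as $\tau\to\infty$. For $n=3/2$ the last statement is exactly $c_1\sim12/\tau$. Define
$$I_af(\tau)=\int_\tau^\infty e^{a(\tau-\tau')}f(\tau')\,d\tau',\qquad Tf(\tau)=\int_{\tau_0}^\tau e^{-\int_{\tau'}^\tau\mu}\,(I_\alpha I_{\nu+1}f)(\tau')\,d\tau'.$$
Since $\theta k<\alpha<\nu+1$, the growth bound excludes the modes $e^{\alpha\tau}$ and $e^{(\nu+1)\tau}$ from $(D+\mu)w$. Thus
$$w=w(\tau_0)e^{-\int_{\tau_0}^\tau\mu}+Tg-T\mathcal Rw. \tag{4.5}$$

Consider the following two norms on $[\tau_0,\infty)$:
$$|w|_a=\sup\Big(\frac{|w|}{\tilde\omega}+\frac{|Dw|+|D^2w|}{\omega}\Big),\qquad |w|_b=\sup\kappa^{-\theta}\sum_{j\le2}|D^jw|.$$
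Uniformly in $\tau_0$, we have $|Tf|_b\le C\sup\kappa^{-\theta}|f|$ and $|Tf|_a\le C\sup|f|/\omega$. The first bound follows from $0<\theta k<\alpha$. For the second, $I_\alpha$ and $I_{\nu+1}$ preserve bounds by the decreasing weight $\omega$. The last integration is bounded using $\delta k<\beta$ if $n\neq3/2$, and using
$$\tau^{-2}\int_{\tau_0}^\tau\tau'^{-1/2}d\tau'\le2\tau^{-3/2}$$
if $n=3/2$. The derivatives are bounded using $DTf=I_\alpha I_{\nu+1}f-\mu Tf$.

For $\tau_*$ large, $T\mathcal R$ therefore has norm at most $1/2$ in both norms. The first two terms on the right of (4.5) have $|\cdot|_a\le C$. So the unique solution of (4.5) with $|w|_b<\infty$ satisfies $|w|_a\le C$. The equation and (4.1) then bound $D^4u$. Finally, $|u|\le|u(\tau_0)|+C\int_{\tau_0}^\infty\tilde\omega\le C$. The half-line $\tau<0$ is treated by reflection. ∎

**Lemma 7.** *There is $K=K(n)\ge1$ such that the following hold for $f\in X_0$.*

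*(a) If $\operatorname{Re}\lambda\ge0$ and $|\lambda|\ge K^2/\sigma$, then $\lambda+A:X_1\to X_0$ is bijective and*
$$|\lambda|\,\|(\lambda+A)^{-1}f\|_{0,\sigma}\le C\|f\|_{0,\sigma}.$$

*(b) If $0<\sigma'\le\sigma$, then $\|(K^2/\sigma+A)^{-1}f\|_{0,\sigma}\le C\sigma(\sigma/\sigma')^{3/4}[f]_{\sigma'}$.*

*Proof.* For $\lambda$ as in (a), put
$$m=|\lambda|/\kappa,\qquad l=(1+m)^{-1/4},\qquad Z=|\lambda|^{-1}U_\sigma\,(1+K^2/m)^{\theta-1}.$$

*Step 1: coercivity.* Write $L=Z^{-1}\kappa^{-1}AZ=D^4+\sum_{j\le3}b_jD^j$. The $b_j$ are real, and they and their derivatives are bounded independently of $K,\lambda,\sigma$. Integration by parts gives
$$\operatorname{Re}\int Lv\,\bar v\,d\tau=\int|D^2v|^2+e_1|Dv|^2+e_0|v|^2\,d\tau,$$
where
$$e_1=-b_2+\tfrac32Db_3,\qquad e_0=b_0-\tfrac12Db_1+\tfrac12D^2b_2-\tfrac12D^3b_3 .$$

On the set $\{m\le K\}$ we have $\kappa\ge\sigma\kappa\ge K$ and $K^2/m\ge K$. Hence, uniformly on this set as $K\to\infty$, $D\log Z=\gamma\operatorname{sgn}\tau+o(1)$, and its derivatives are $o(1)$. So $e_1=-\pi''(\gamma)/2+o(1)$ and $e_0=\pi(\gamma)+o(1)$ there. By (3.2), both are bounded below by a positive constant.

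For large $K$, the complement $\{m>K\}$ is an interval of length at least $1$. On it we interpolate $Dv$ between $v$ and $D^2v$. This gives
$$\operatorname{Re}\int Lv\,\bar v\ge c\|v\|_{W^{2,2}}^2-\frac CK\int m|v|^2,\qquad\Big|\int Lv\,\bar v\Big|\le C\|v\|^2_{W^{2,2}},$$
with $c,C$ independent of $K$.

Let $\mathfrak a$ be the form of $L+\lambda/\kappa$ on $W^{2,2}(\mathbb R)$. Add to $\operatorname{Re}\mathfrak a(v,v)$ a small fixed multiple of $\operatorname{sgn}(\operatorname{Im}\lambda)\operatorname{Im}\mathfrak a(v,v)$, and then fix $K$ large. We obtain
$$|\mathfrak a(v,v)|\ge c\Big(\|v\|^2_{W^{2,2}}+\int m|v|^2\Big)\ge c'\|v\|_l^2,\qquad \|v\|_l^2:=\sum_{j=0}^2\|l^{j-2}D^jv\|_2^2 .$$
The last inequality uses $\|l^{-1}Dv\|_2^2\le(\|D^2v\|_2+C\|Dv\|_2)\|l^{-2}v\|_2$.

*Step 2: a pointwise bound.* Suppose that
$$f=\kappa(g+Dg_1),\qquad |g|\le l^{-4}Z,\qquad|g_1|\le l^{-3}Z. \tag{4.6}$$
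Given $\tau_1\in\mathbb R$, let $z(\tau)=\int_{\tau_1}^\tau l^{-1}$ and $\psi=\langle z\rangle$. Then $|D^j\psi|\le Cl^{-j}$ for $j=1,2$. For $0<\eta\le1$, the form $\mathfrak a(e^{\eta\psi}v,e^{-\eta\psi}\varphi)$ therefore differs from $\mathfrak a(v,\varphi)$ by at most $C\eta\|v\|_l\|\varphi\|_l$. Fix $\eta$ small. The Lax–Milgram theorem gives a unique solution $u=Ze^{\eta\psi}v$ of $(\lambda+A)u=f$ with $v\in W^{2,2}$. It satisfies
$$\|v\|_l^2\le C\int e^{-2\eta\psi}l^{-4}\,d\tau=C\int e^{-2\eta\langle z\rangle}l^{-3}\,dz\le C\,l(\tau_1)^{-3}.$$
Here we used $|\partial_zl^{-1}|\le C$ and $l\le1$. On the other hand,
$$\sup l^{-3}|v|^2\le\int\big|D(l^{-3}|v|^2)\big|\,d\tau\le C\|v\|_l^2 .$$
Thus $|u(\tau_1)|\le CZ(\tau_1)$.

Since $l^{-1}-1$ is integrable, $\psi-|\tau|$ is bounded. So the space $Ze^{\eta\psi}W^{2,2}$, and with it $u$, does not depend on $\tau_1$. We conclude that
$$|u|\le CZ\le CU_\sigma/|\lambda|. \tag{4.7}$$
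This space contains $X_1$, so $\lambda+A$ is injective on $X_1$. If $f\in X_0$, then $u\in X_1$ by Lemma 6, because $Z=O(\kappa^\theta)$.

*Step 3: conclusion.* We have $\kappa l^{-4}Z\ge K^{-2}U_\sigma$. So (a) follows from (4.7) with $g_1=0$.

For (b), take $\lambda=K^2/\sigma$. Then $Z=K^{-2}\omega_\sigma(1+\sigma\kappa)^\theta\ge K^{-2}\omega_{\sigma'}$, and $\ell_{\sigma'}^{-3}\le(\sigma/\sigma')^{3/4}l^{-3}$. Hence (4.6) holds up to a factor $C(\sigma/\sigma')^{3/4}[f]_{\sigma'}$, and (4.7) gives (b). ∎

By (a), $-\sigma A$ is sectorial in $(X_0,\|\cdot\|_{0,\sigma})$, uniformly in $\sigma$. We use two standard facts about sectorial operators, neither of which requires a dense domain: the smoothing estimates for the semigroup [14, §2.1], and maximal Hölder regularity [14, Theorem 4.3.1]. Combined with Lemma 6, they read as follows. First,
$$\|(\sigma A)^je^{-sA}v\|_{1,\sigma}\le C_j\,\sigma^{-1}\|v\|_{0,\sigma}\qquad(\sigma/4\le s\le\sigma,\ j\ge0). \tag{4.8}$$
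Second, if $f(0)=0$ and $v_s+Av=f$ with $v(0)=0$, then
$$\|v(\sigma\,\cdot)\|_{C^{1/2}([0,1];\|\cdot\|_{1,\sigma})}\le C\|f(\sigma\,\cdot)\|_{C^{1/2}([0,1];\|\cdot\|_{0,\sigma})}. \tag{4.9}$$

## 5. Proof of Theorem 1

The resolvent of $A$ is compact. By Lemma 6, every bounded solution of $A\phi=\lambda\phi$ lies in $X_1$. So the spectrum of $A$ is the set of numbers $\lambda$ in the theorem.

Call a kernel $\Gamma$ on an open interval *oscillatory* if $\det[\Gamma(\xi_i,\xi_j')]\ge0$ for all strictly increasing tuples $\xi,\xi'$ of equal length, with strict inequality when $\xi=\xi'$. We use two classical results [5, 17].

* **Green kernels.** If $f_1,f_2>0$ and $f_1/f_2$ is strictly increasing, then $f_1(\min(\xi,\xi'))f_2(\max(\xi,\xi'))$ is oscillatory.
* **The Kellogg–Gantmacher–Krein theorem.** Let a kernel, not necessarily symmetric, be continuous on $[a,b]^2$ and oscillatory on $(a,b)$. Then the nonzero spectrum of its integral operator on $C[a,b]$ is an infinite, strictly decreasing sequence of positive, algebraically simple eigenvalues. The $j$-th eigenfunction has exactly $j-1$ zeros in $(a,b)$.

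*Step 1: the factors at infinity.* Put
$$\hat{\mathcal C}=\frac{\rho^2}{HG}\,\mathcal C,\qquad\hat{\mathcal B}=\kappa^{-1}\mathcal B\circ\frac{HG}{\rho^2}.$$
Then $\hat{\mathcal B}\hat{\mathcal C}=\kappa^{-1}A$, and
$$\hat{\mathcal C}=-D^2-\big(D\log(H\rho/\hat G)\big)D+(n+4)\hat J/\hat G,$$
where
$$\hat G=\frac{\rho^2G}{H^2}=(4-n)a_1^2-4a_2,\qquad\hat J=\frac{\rho^4J}{H^3}=2a_2^2-a_1^2a_2-xa_1a_3.$$
By (2.1), $\hat G\to\nu k>0$ and $\hat J\to0$. So $\hat{\mathcal C}$ has coefficients in $\mathcal S$, and its limit polynomial at $+\infty$ is $-\zeta(\zeta-\nu-1)$. Comparing coefficients in the product shows that $\hat{\mathcal B}$ also has coefficients in $\mathcal S$, with limit polynomial $-(\zeta+\beta)(\zeta-\alpha)$. For both factors the roots satisfy $\zeta_-\le0<\theta k<\zeta_+$.

*Step 2: their Green functions.* Consider an equation $-(Mw')'+qw=0$ on $I$, with $M$ and $q$ even and positive. The even solution $w_0$ with $w_0(0)=1$ is positive, and $Mw_0'\ge c>0$ near $x=1$. Hence $1/(Mw_0^2)\le w_0'/(cw_0^2)$ is integrable there. So
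$$w_1(x)=w_0(x)\int_{-1}^x\frac{dx'}{Mw_0^2}$$
is a positive solution, and $w_1(x)/w_1(-x)$ increases strictly from $0$ to $\infty$.

By Lemma 3 this applies to $\mathcal B$. Thus $\hat{\mathcal B}f_1=0$ has a positive solution such that, with $f_2(\tau)=f_1(-\tau)$, the ratio $f_1/f_2$ increases strictly from $0$ to $\infty$.

The Poincaré–Perron theorem [11, Ch. X] gives a fundamental system whose logarithmic derivatives tend to $\zeta_-$ and $\zeta_+$ at $+\infty$. Since $f_2/f_1\to0$, it follows that $D\log f_1\to\zeta_+$ and $D\log f_2\to\zeta_-$ there. Consequently $D\log(f_1\kappa^{-\theta})$ has positive limits at both ends of $\mathbb R$. The Green function
$$\Gamma_B(\tau,\tau')=\frac{f_1(\min(\tau,\tau'))\,f_2(\max(\tau,\tau'))}{(f_2Df_1-f_1Df_2)(\tau')}$$
is oscillatory. On the diagonal it equals $1/(D\log f_1-D\log f_2)$, which is bounded. Therefore
$$0<\Gamma_B(\tau,\tau')\le C\,\kappa(\tau)^\theta\kappa(\tau')^{-\theta}e^{-c|\tau-\tau'|}. \tag{5.1}$$
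No nonzero combination of $f_1$ and $f_2$ is $O(\kappa^\theta)$. Hence $w=\int\Gamma_B\,\hat{\mathcal B}w\,d\tau'$ whenever $w$ and $\hat{\mathcal B}w$ are bounded.

Apply this to $w=\hat{\mathcal C}1=(n+4)\hat J/\hat G$. Since $\hat{\mathcal B}w=(n+4)/\kappa>0$, we get $J>0$. So the same construction applies to $\mathcal C$. It gives an oscillatory Green function $\Gamma_C$ for $\hat{\mathcal C}$, which also satisfies (5.1).

*Step 3: the spectrum.* For $u\in X_1$, the functions $u$, $\hat{\mathcal C}u$ and $\kappa^{-1}Au$ are bounded. Hence
$$u(\tau)=\int\Gamma(\tau,\tau')\,(\kappa^{-1}Au)(\tau')\,d\tau',\qquad\Gamma(\tau,\tau')=\int\Gamma_C(\tau,z)\Gamma_B(z,\tau')\,dz.$$
In particular $A$ is injective, and so invertible. By (5.1), $\Gamma$ is continuous and $\Gamma\le C\kappa(\tau)^\theta\kappa(\tau')^{-\theta}$. The Cauchy–Binet formula gives
$$\det[\Gamma(\tau_i,\tau'_j)]=\int_{z_1<\dots<z_r}\det[\Gamma_C(\tau_i,z_j)]\,\det[\Gamma_B(z_i,\tau'_j)]\,dz .$$
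The integrand is nonnegative. When the tuples $\tau$ and $\tau'$ coincide, it is positive near $z=\tau$. So $\Gamma$ is oscillatory.

Fix $0<\vartheta<\min(\frac12,1-\theta-\delta)$. The variable $\xi$ with $d\xi=\kappa^{-\vartheta}d\tau$ ranges over a bounded interval. The space $\mathcal X=\kappa^{\theta+\vartheta}C[-1,1]$ satisfies $X_1\subset\mathcal X\subset X_0$. On $\mathcal X$, the operator $A^{-1}$ is conjugate to the integral operator with respect to $d\xi'$ with kernel
$$\kappa(\tau)^{-\theta-\vartheta}\,\Gamma(\tau,\tau')\,\kappa(\tau')^{\theta+2\vartheta-1}\le C\kappa(\tau)^{-\vartheta}\kappa(\tau')^{2\vartheta-1}.$$
This kernel is oscillatory and extends continuously, by zero, to the closed square.

All generalized eigenfunctions of $A^{-1}$ for nonzero eigenvalues lie in $X_1$. So these eigenvalues and their multiplicities are the same in $\mathcal X$ and in $X_0$. The Kellogg–Gantmacher–Krein theorem now gives the sequence $\lambda_j$, its simplicity, and the number of zeros of $\phi_j$. Finally, $A1=n+4$ and the function $1$ has no zeros. Hence $\lambda_1=n+4$. ∎

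Let $\Pi_j$ be the rank-one spectral projections. The graph norm of $A$ is equivalent to the norm of $X_1$. So the spectral decomposition of analytic semigroups [14, §2.3] gives, for any real $b$ that is not an eigenvalue,
$$\Big\|e^{-sA}-\sum_{\lambda_j<b}e^{-\lambda_js}\Pi_j\Big\|_{X_1\to X_1}\le C_be^{-bs}\qquad(s\ge0). \tag{5.2}$$

## 6. Proof of Theorem 2

### 6.1. The nonlinearity

**Lemma 8.** *The map $F$ is holomorphic from the complex ball $\{\|u\|_{1,\sigma}<\frac12\}$ to $X_0$. On this ball, $\|F(u)\|_{0,\sigma}+[F(u)]_\sigma\le C$.*

*Proof.* By a monomial of order $r$ we mean an expression
$$a(\tau)(1+u)^{-n-3-i}D^{j_1}u\cdots D^{j_i}u,$$
where $a\in\mathcal S$, $i\ge1$, each index $j_1,\dots,j_i$ is at least $1$, and $j_1+\dots+j_i=r$. By (1.4), $V(1+u)=x(1+u)^{-n-3}+Q/a_3$, where $Q$ is a sum of monomials of order at most $3$. Therefore
$$F(u)=(1+u)^{-n-3}-(1+u)+\kappa\tilde Q,\qquad\tilde Q=xa_3D\big[(1+u)^{-n-3}\big]+(D+3x+na_1)Q .$$
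Here $\tilde Q$ is a sum of monomials of order at most $4$. Comparison with the linearization shows that those with $i=1$ add up to $-(1+u)^{-n-4}Pu$. In particular, the monomial of order $1$ has coefficient $-c_1$.

By (4.1), each monomial of order $r$ in $\tilde Q$ is bounded by $C\ell_\sigma^{-r}\omega_\sigma$. This bounds $\|F(u)\|_{0,\sigma}$. It also proves holomorphy, since each monomial is a bounded multilinear expression times a power of $1+u$.

Let $g_1$ be the part of $Q$ of order exactly $3$. Then $\tilde Q-Dg_1$ has order at most $3$, and the same monomial of order $1$ as $\tilde Q$. By (4.1) again, both $g_1$ and $g=\kappa^{-1}F(u)-Dg_1$ are bounded by $C\ell_\sigma^{-3}\omega_\sigma$. ∎

For functions on the time interval $(0,1]$, define
$$
\begin{aligned}
\|u\|_{\mathcal E}&=\sup_{0<\sigma\le1}\|u(\sigma\,\cdot)\|_{C^{1/2}([\frac12,1];\ \|\cdot\|_{1,\sigma})},\\
\|f\|_{\mathcal F}&=\sup_{0<\sigma\le1}\|f(\sigma\,\cdot)\|_{C^{1/2}([\frac12,1];\ \|\cdot\|_{0,\sigma}+[\cdot]_\sigma)}.
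\end{aligned}
$$
On a shorter interval $(0,T]$ we restrict to $\sigma\le T$.

Let $N(u)=F(u)+Au$, so that $N(0)=0$ and $N'(0)=0$. Lemma 8 and Cauchy's estimates bound $N''$ on the ball of radius $\frac14$, uniformly in $\sigma$. Write $N(u)-N(v)=\int_0^1N'(v+\xi(u-v))(u-v)\,d\xi$ and use the product rule for Hölder norms. For $u,v$ small in $\mathcal E$ this gives
$$\|N(u)-N(v)\|_{\mathcal F}\le C(\|u\|_{\mathcal E}+\|v\|_{\mathcal E})\|u-v\|_{\mathcal E}. \tag{6.1}$$

### 6.2. The unit time interval

**Proposition 9.** *If $\|u_0\|_*$ is small, then (1.5) has a solution on $(0,1]$ with $u(s)\to u_0$ weakly-$*$ in $L^\infty$ as $s\to0$, and*
$$\|u\|_{\mathcal E}\le C\|u_0\|_*,\qquad\|u-e^{-sA}u_0\|_{\mathcal E}\le C\|u_0\|_*^2 .$$
*On any interval $(0,T]\subset(0,1]$, it is the only solution with this initial value whose $\mathcal E$-norm is below a fixed constant $r_0(n)>0$.*

*Proof.* We first show that $\|e^{-sA}u_0\|_{\mathcal E}\le C\|u_0\|_*$. This follows from (4.8), because $\sigma^{-1}\|v\|_{0,\sigma}$ is at most $\|v\|_\infty$ if $n\ne3/2$, and at most $\|\langle\tau\rangle^{5/2}v\|_\infty$ if $n=3/2$. For the component $v\in X_1$ in (4.3), use instead $\|(sA)^je^{-sA}v\|_{1,1}\le C\|v\|_{1,1}$ for $j=0,1$.

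Next let $\mathcal Df(s)=\int_0^se^{-(s-s')A}f(s')\,ds'$. We claim that
$$\|\mathcal Df\|_{\mathcal E}\le C\|f\|_{\mathcal F}. \tag{6.2}$$
Fix $\sigma$ and let $s\in[\sigma/2,\sigma]$. Take a smooth cutoff $\chi$ on the scale $\sigma$, with $\chi=0$ on $[0,\sigma/8]$ and $\chi=1$ on $[\sigma/4,\sigma]$. Norms at comparable scales are uniformly equivalent, so (4.9) controls $\mathcal D(\chi f)$.

For $s'\le\sigma/4$, write $f(s')=(K^2/\sigma+A)v$. By (4.8) and Lemma 7(b),
$$\|(\sigma\partial_s)^je^{-(s-s')A}f(s')\|_{1,\sigma}\le C\sigma^{-2}\|v\|_{0,\sigma}\le C\sigma^{-1/4}s'^{-3/4}\|f\|_{\mathcal F}\qquad(j=0,1).$$
Integrating over $0<s'<\sigma/4$ controls $\mathcal D((1-\chi)f)$ and proves (6.2).

By (6.1) and (6.2), the map $u\mapsto e^{-sA}u_0+\mathcal DN(u)$ is a contraction on a small ball of $\mathcal E$. Its fixed point solves (1.5), is real for real data, and satisfies both estimates.

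By Lemma 7(b) with $\sigma=1$, $(K^2+A)^{-1}\mathcal DN(u)(s)=O(s^{1/4})$ in $X_0$. Hence
$$(K^2+A)^{-1}u(s)\to(K^2+A)^{-1}u_0\quad\text{in }X_0\text{ as }s\to0. \tag{6.3}$$
So $u(s)\to u_0$ in distributions, and weakly-$*$ because $u$ is bounded.

Conversely, consider any small solution that attains $u_0$ weakly-$*$. It satisfies (6.3), by Lemma 6 and the compactness of $X_1\subset C[-1,1]$. Apply $(K^2+A)^{-1}$ to Duhamel's formula on $[s_0,s]$ and let $s_0\to0$. This shows that the solution is a fixed point of the same contraction. ∎

### 6.3. Global existence

From now on $\|\cdot\|=\|\cdot\|_{1,1}$, $s_j=j/2$ and $u_0=Y_0'-1$. Since $\|\cdot\|_*\le\|\cdot\|$, we can restart Proposition 9 at each $s_j$, $j\ge1$, as long as $\|u(s_j)\|$ is small. A solution that is small in $C^{1/2}([0,T];X_1)$ is small in $\mathcal E$. So successive pieces agree on their overlaps, and
$$\|u(s)-e^{-(s-s_j)A}u(s_j)\|\le C\|u(s_j)\|^2\qquad(s_{j+1}\le s\le s_{j+2}). \tag{6.4}$$

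By (5.2), $\|e^{-sA}\|_{X_1\to X_1}\le Ce^{-\lambda_1s}$. Hence $M_j=e^{\lambda_1s_j}\|u(s_j)\|$ satisfies
$$M_j\le C\varepsilon+C\sum_{1\le i<j}e^{-\lambda_1s_i}M_i^2 .$$
For small $\varepsilon$, induction gives $M_j\le2C\varepsilon$. The solution is therefore global, and
$$\|u(s)\|\le C\varepsilon e^{-\lambda_1s}\qquad(s\ge\tfrac12). \tag{6.5}$$

### 6.4. The solution is classical

We have $u_s=F(u)\in C^{1/2}_{\rm loc}((0,\infty);X_0)$. A difference quotient $v$ of $u$ in time solves $v_s+Av=Bv$, where $B$ is an average of values of $N'$. Multiplication by $B$ has norm $O(\varepsilon)$ between the spaces in (4.9). Here we take $\sigma$ comparable to $\min(s,1)$.

For a time cutoff $\chi$ we have $(\chi v)_s+A\chi v=B\chi v+\chi'v$. Apply (4.9) and absorb $B\chi v$. This bounds the difference quotients in $C^{1/2}_{\rm loc}((0,\infty);X_1)$, so $u\in C^1((0,\infty);X_1)$. Inside $I$, equation (1.5) is quasilinear and locally uniformly parabolic. Interior Schauder estimates show that $u$ is smooth there.

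Put $Y_x=R(1+u)$ and
$$Y(t,0)=Y_0(0)+\int_0^tV(Y_x)(t',0)\,dt'.$$
The integrand is $O(\varepsilon t'^{-3/4})$ near $t'=0$. By (1.5), $Y_t=V(Y_x)$. Moreover $Y\in C^1((0,\infty)\times[-1,1])$, and $Y(t,\cdot)\to Y_0$ uniformly as $t\to0$.

Define $h(t,Y)=H/Y_x$ and $y_\pm=Y(t,\pm1)$. Then $h$ solves the continuity equation with velocity $Y_t=h^{n-1}h_{yyy}$. This velocity is continuous up to the contact lines, where it equals $\dot y_\pm$. For each $t>0$ we also have $h=O(H)$ and $h_y=O(H/\rho)$, and both tend to zero at the contact lines. So $h$ is a classical solution of (1.1).

### 6.5. The sharp rate

Suppose that a solution satisfies (6.4), and that $\|u(s)\|\le C\varepsilon e^{-as}$ for $s\ge1$. Let $0<b<2a$, with $b$ not an eigenvalue. Then, in $X_1$,
$$u(s)=\sum_{\lambda_i<b}d_ie^{-\lambda_is}\phi_i+O(\varepsilon e^{-bs}),\qquad d_i\phi_i=e^{\lambda_i}\Pi_iu(1)+O(\varepsilon^2). \tag{6.6}$$
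Indeed, for $\lambda_i<b$ the sequence $e^{\lambda_is_j}\Pi_iu(s_j)$ has increments $O(\varepsilon^2e^{(\lambda_i-2a)s_j})$, by (6.4). By (5.2), the remaining component of $u(s_j)$ is bounded by
$$C\varepsilon e^{-bs_j}+C\varepsilon^2\sum_{i<j}e^{-b(s_j-s_i)}e^{-2as_i}\le C\varepsilon e^{-bs_j}.$$
Intermediate times follow from (6.4).

By (6.5) we may take $a=\lambda_1$ and $\lambda_1<b<\min(\lambda_2,2\lambda_1)$. Since $\phi_1=1$, we get
$$u=d_1R^{-n-4}+O(\varepsilon R^{-b}),\qquad d_1=O(\varepsilon).$$
Set $t_*=d_1$. Then $R_*/R=1+t_*R^{-n-4}+O(\varepsilon^2R^{-2n-8})$. Therefore $\tilde u=Y_x/R_*-1$ is $O(\varepsilon R_*^{-b})$ in $X_1$.

As a function of $\tilde s=\log R_*$, the function $\tilde u$ solves (1.5) again. For $\tilde s\ge1$ it is small in $C^{1/2}(X_1)$ on unit intervals. By uniqueness it satisfies (6.4). Its coefficient $d_1$ vanishes, because $b>\lambda_1$. Each application of (6.6) now nearly doubles the decay rate, until the rate reaches $\lambda_2$. After finitely many steps,
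$$\tilde u=d_2R_*^{-\lambda_2}\phi_2+O(\varepsilon R_*^{-b'}),\qquad b'>\lambda_2,\quad d_2=O(\varepsilon). \tag{6.7}$$

Since $V(1)=x$ vanishes at $x=0$,
$$Y_t(t,0)=R_*^{-n-3}V(1+\tilde u)\big|_{x=0}=O\big(\varepsilon\dot R_*R_*^{-\lambda_2}\big).$$
Hence $Y(t,0)=y_*+O(\varepsilon R_*^{1-\lambda_2})$ for some $y_*=Y_0(0)+O(\varepsilon)$. Together with (6.7), this proves (1.7) for $\tilde s\ge1$. For earlier times, (1.7) follows from $\|u\|_\infty+|Y(t,0)-Y_0(0)|\le C\varepsilon$.

Let $\tilde Y=(Y-y_*)/R_*$. The bound for $y_\pm$ is (1.7) at $x=\pm1$. The bound for $h$ follows from the identity $R_*h(t,y_*+R_*\tilde Y)=H/\tilde Y_x$, since $H$ is Lipschitz on $\mathbb R$.

For optimality, take $u_0=\varepsilon\phi_2$ with $\|\phi_2\|_*=1$. Then $u=\varepsilon e^{-\lambda_2s}\phi_2+O(\varepsilon^2)$ for $\frac12\le s\le2$. By (6.6), $t_*=O(\varepsilon^2)$, and in (6.7) we have $d_2=\varepsilon+O(\varepsilon^2)\ne0$. Any other time shift leaves a larger error, of order $R^{-\lambda_1}$, and $y_*$ does not affect $Y_x$. This proves Theorem 2. ∎

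### 6.6. Data between two multiples of the profile

It remains to justify the example after Theorem 2. Suppose that $|h_0-H|\le\varepsilon H$ and $\int h_0=\int H$. Let $\mathcal M(x)=\int_{-1}^xH$. Then $\mathcal M(Y_0(x))/\mathcal M(x)=1+O(\varepsilon)$.

The derivative of $\log H$ with respect to $\log\mathcal M$ is $\mathcal MH'/H^2$. By (1.3) and (2.1), it is bounded on $(-1,\frac12]$. Hence $H(Y_0(x))/H(x)=1+O(\varepsilon)$ for $x\le0$, and likewise for $x\ge0$ by reflection. So $Y_0'=H/h_0(Y_0)=1+O(\varepsilon)$ almost everywhere, and Theorem 2 applies when $n\ne3/2$.

## References

1. F. B. Belgacem, M. V. Gnann, C. Kuehn, *A dynamical systems approach for the contact-line singularity in thin-film flows*, arXiv:1602.02733.
2. F. Bernis, L. A. Peletier, S. M. Williams, *Source type solutions of a fourth order nonlinear degenerate parabolic equation*, Nonlinear Anal. 18 (1992), 217–234.
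3. A. J. Bernoff, T. P. Witelski, *Linear stability of source-type similarity solutions of the thin film equation*, Appl. Math. Lett. 15 (2002), 599–606.
4. J. A. Carrillo, G. Toscani, *Long-time asymptotics for strong solutions of the thin film equation*, Comm. Math. Phys. 225 (2002).
5. F. R. Gantmacher, M. G. Krein, *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.
6. L. Giacomelli, M. V. Gnann, H. Knüpfer, F. Otto, *Well-posedness for the Navier-slip thin-film equation in the case of complete wetting*, J. Differential Equations 257 (2014), 15–81.
7. L. Giacomelli, M. V. Gnann, F. Otto, *Regularity of source-type solutions to the thin-film equation with zero contact angle and mobility exponent between 3/2 and 3*, European J. Appl. Math. 24 (2013).
8. M. V. Gnann, *Well-posedness and self-similar asymptotics for a thin-film equation*, SIAM J. Math. Anal. 47 (2015).
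9. M. V. Gnann, S. Ibrahim, *Well-posedness and stability of the self-similar profile for a thin-film equation with gravity*, arXiv:2602.16549.
10. M. V. Gnann, A. C. Wisse, *Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime*, arXiv:2310.20400.
11. P. Hartman, *Ordinary Differential Equations*, 2nd ed., SIAM, 2002.
12. H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012).
13. J. Li, X. Liu, D. Peschka, *Local well-posedness and global stability of one-dimensional shallow water equations with surface tension and constant contact angle*, arXiv:2401.03911.
14. A. Lunardi, *Analytic Semigroups and Optimal Regularity in Parabolic Problems*, Birkhäuser, 1995.
15. D. Matthes, R. J. McCann, G. Savaré, *A family of nonlinear fourth order equations of gradient flow type*, Comm. Partial Differential Equations 34 (2009).
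16. R. J. McCann, C. Seis, *The spectrum of a family of fourth-order nonlinear diffusions near the global attractor*, Comm. Partial Differential Equations 40 (2015).
17. A. Pinkus, *Spectral properties of totally positive kernels and matrices*, in Total Positivity and its Applications, Kluwer, 1996.
18. C. Seis, *The thin-film equation close to self-similarity*, Anal. PDE 11 (2018).
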